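\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ca}{\mathcal C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\bf\Large Wiener sausages and the two-term Weyl law\\[4pt]
for a Brownian crack}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}\small
\noindent{\slshape\bfseries Abstract.}
Remove a Brownian path of duration $t$ from a three-dimensional domain which
obeys Weyl's two-term law. We prove that, almost surely, the number of
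Dirichlet eigenvalues below $k^2$ drops by $\kappa tk^2+o(k^2)$, where $\kappa$
is an explicit multiple of the mean capacity of a Brownian loop. No averaging
over $k$ is involved. In particular, all high frequencies are raised by
asymptotically the same amount. This is a Weyl--Berry law for a fractal of the
critical dimension two, at which the classical remainder estimate is larger
than the term to be found. The proof combines Wiener sausage estimates with
the fact that almost every straight line misses the path.

\medskip
\noindent{\slshape\bfseries AMS Classification 2020.} 60J65, 35P20, 60F15.
\end{quote}

\section{Introduction}

Let $B$ be a standard Brownian motion in $\R^3$ starting at the origin, and
write $B[a,b]=\{B_s:a\le s\le b\}$. For a compact set $K$, consider the Wiener
sausage
$$S^K(0,t)=B[0,t]+K .$$
We write $m$ for Lebesgue measure and $\Ca$ for Newtonian capacity, normalized
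so that the unit ball has capacity $2\pi$. The first statement below is due to
Kesten, Spitzer and Whitman (see \cite{IM}, \cite{Sp}). The second is due to
Cs\'aki and Hu \cite{CH}, and refines the central limit theorem of Le Gall
\cite{LG}.

\medskip
\noindent{\bf Theorem A} {\it As $t\to\infty$,
\begin{align}
t^{-1}m(S^K(0,t))&\to\Ca(K)\qquad\text{a.s. and in }L^1,\label{ksw}\\
m(S^K(0,t))&=\Ca(K)t+\frac{\Ca(K)^2}{\pi\sqrt2}\,\beta(t\log t)
+o\big(t^{1/2}(\log t)^{1/4+\delta}\big)\quad\text{a.s.},\label{asip}
\end{align}
where $\beta$ is a linear Brownian motion and $\delta>0$ is arbitrary.}

\medskip
Much of the interest in these volumes comes from heat conduction and spectral
theory \cite{Sp}, \cite{Kac}. For an open set $U\subset\R^3$, let
$A_U=\sqrt{-\Delta_U}$, where $\Delta_U$ is the Dirichlet Laplacian. If $U$ is
bounded, denote the eigenvalues of $A_U$ by $\mu_1(U)\le\mu_2(U)\le\cdots$, and
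put $N_U(k)=\#\{j:\mu_j(U)\le k\}$. Weyl's two-term law
\begin{equation}\label{weyl}
N_\Omega(k)=\frac{m(\Omega)}{6\pi^2}k^3-\frac{|\partial\Omega|}{16\pi}k^2+o(k^2)
\end{equation}
holds for boxes, for balls and, by a theorem of Ivrii \cite{Iv}, for every
smooth domain whose periodic billiard trajectories have measure zero. Berry
\cite{Be} asked what becomes of the second term when the boundary is a fractal.

Let $L$ be the range of a Brownian bridge from $0$ to $0$ of duration one,
independent of $B$. By Kac's formula, the effect of an obstacle $F$ on the heat
trace is governed by the volume of $F+\sqrt s\,L$. For $F=B[0,t]$ this set is a
Wiener sausage, and (\ref{ksw}) predicts a second term with coefficient
\begin{equation}\label{kappa}
\kappa=\frac{\E\,\Ca(L)}{2(2\pi)^{3/2}}
\end{equation}
per unit of time. However, Tauberian theorems do not turn the second term of a
heat trace into the second term of a counting function, even when the boundary
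is smooth. Our aim is to prove the prediction for the counting function itself.

Call a bounded open set $\Omega$ \emph{admissible} if
\begin{equation}\label{adm}
\lim_{\delta\to0}\ \limsup_{k\to\infty}\
k^{-2}\big(N_\Omega(k+\delta)-N_\Omega(k-\delta)\big)=0 .
\end{equation}
Every set which satisfies (\ref{weyl}) is admissible.

\begin{theorem}\label{T}
Almost surely, for every $t\ge0$ and every admissible $\Omega\supset B[0,t]$,
$$N_\Omega(k)-N_{\Omega\setminus B[0,t]}(k)=\kappa\,t\,k^2+o(k^2),
\qquad k\to\infty .$$
The constant (\ref{kappa}) satisfies $0<\kappa<1/8$.
\end{theorem}

\begin{corollary}\label{C}
Almost surely, if $\Omega\supset B[0,t]$ satisfies (\ref{weyl}), then
\begin{gather*}
N_{\Omega\setminus B[0,t]}(k)=\frac{m(\Omega)}{6\pi^2}k^3
-\Big(\frac{|\partial\Omega|}{16\pi}+\kappa t\Big)k^2+o(k^2),\\
\lim_{j\to\infty}\big(\mu_j(\Omega\setminus B[0,t])-\mu_j(\Omega)\big)
=\frac{2\pi^2\kappa\,t}{m(\Omega)} .
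\end{gather*}
\end{corollary}

The $\epsilon$-neighbourhood of $B[0,t]$ has volume asymptotic to
$2\pi t\epsilon$, like that of a surface of area $\pi t$. So the new term is
proportional to the Minkowski content of the path. A smooth two-sided crack of
this area would contribute $t/8$ to the coefficient in (\ref{weyl}). The
Brownian crack contributes strictly less.

Let us compare with earlier work. Brossard and Carmona \cite{BC} identified the
role of the Minkowski dimension $D$ of the boundary. When the upper Minkowski
content is finite, Lapidus \cite{La} bounded the remainder in the one-term Weyl
law by $O(k^D)$ for $D>2$, but only by $O(k^2\log k)$ for $D=2$. The Brownian
path has $D=2$, so this bound does not even give the order of the term in
Theorem \ref{T}. Second terms have been found for sets built from infinitely
many simple components or layers, deterministic or random \cite{FV}, \cite{LV},
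\cite{MV}, \cite{CCH}. In general they are not determined by the Minkowski
content \cite{LP}, \cite{X}. For Lipschitz domains, Frank and Larson \cite{FL}
obtained the second term after averaging over $k$. The closest work on our
region is that of van den Berg, Bolthausen and den Hollander \cite{BBH}, who
used the Wiener sausage to expand the heat content outside a Brownian path. We
know of no earlier two-term result for its counting function.

Smoothing $N_U$ over a frequency window of width $1/\tau$ amounts to following
waves for a time $\tau$. The proof has two steps.

(i) Take for $\tau$ a negative power of $\log k$. The smoothed loss of
eigenvalues is then nearly additive along the path, and it concentrates around
its mean. This mean increases with $t$, hence, by Brownian scaling, with $k$.
Karamata's theorem therefore applies to it, although it does not apply to an
individual path.

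(ii) Remove the smoothing. Plane projections of the path have zero area, so few
wave packets meet it, and times longer than $\tau$ contribute only $o(k^2)$.

In (i) we cut the path into independent pieces and bound the overlaps of their
sausages, following \cite{LG} and \cite{CH}. The idea behind (ii), that a small
set of rays may be discarded, goes back to Duistermaat and Guillemin \cite{DG}
and Ivrii \cite{Iv}.

Section 2 contains estimates which hold for any obstacle. Step (i) and the
other probabilistic estimates are in Section 3. Step (ii), which is
deterministic, is in Section 4. Section 5 completes the proofs. We obtain no
rate of convergence, and in particular no analogue of (\ref{asip}) for the
counting function.

We write $F^r=\{x:\dist(x,F)\le r\}$. The letters $c,c_p,\dots$ denote positive
constants which may change from line to line. They never depend on $k$ or
$\tau$.

\section{Local spectral estimates}

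Our convention for the Fourier transform is
$f(\mu)=\int\hat f(s)e^{is\mu}ds$. Let $\mathcal E_\tau$ be the class of even
continuous functions $f$ such that $f(\mu)=O(|\mu|^{-9})$ and $\hat f$ is
supported in $[-\tau,\tau]$. Operators on $L^2(U)$ are extended by zero to
$L^2(\R^3)$. For $f\in\mathcal E_\tau$,
\begin{equation}\label{cos}
f(A_U)=\int_{-\tau}^{\tau}\hat f(s)\cos(sA_U)\,ds .
\end{equation}

\begin{lemma}\label{L:speed}
Let $g\in L^2(\R^3)$ have compact support $G$, and let the open sets $U,U'$
coincide in a neighbourhood of $G^\tau$. Then $f(A_U)g=f(A_{U'})g$ for every
$f\in\mathcal E_\tau$.
\end{lemma}

\pf By approximation we may take $g\in C_c^\infty(U)$. Dirichlet waves travel
with speed at most one in an arbitrary open set (see \cite{Si}). Hence
$\cos(sA_U)g$ is supported in $G^\tau$ for $|s|\le\tau$. It is therefore also a
solution of the wave equation with values in $H_0^1(U')$. Uniqueness and
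(\ref{cos}) give the claim.\qed

Let $e_U(x,\mu)$ be the value at $(x,x)$ of the kernel of $1_{[0,\mu]}(A_U)$,
with $e_U=0$ for $x\notin U$. The Dirichlet heat kernel is dominated by the free
one, and $1_{[0,\mu]}(A_U)\le\exp(1-A_U^2/\mu^2)$. Thus
\begin{equation}\label{heat}
e_U(x,\mu)\le c\mu^3 .
\end{equation}
Put $[f]_U(x)=\int f(\mu)\,e_U(x,d\mu)$. This is the diagonal of the kernel of
$f(A_U)$. It is monotone in $f$, and its integral is $\tr f(A_U)$ when $U$ is
bounded. In the whole space,
$[f]_{\R^3}=(2\pi^2)^{-1}\int_0^\infty f(\mu)\mu^2d\mu$.

For a compact set $F$ and $f\in\mathcal E_\tau$, define
$$\delta_F(f,x)=[f]_{\R^3}(x)-[f]_{\R^3\setminus F}(x),\qquad
D_F(f)=\int\delta_F(f,x)\,dx .$$
By Lemma \ref{L:speed}, $\delta_F(f,x)$ depends only on the part of $F$ inside
any ball centred at $x$ of radius larger than $\tau$. In particular it vanishes
outside $F^\tau$. If $\Omega$ is bounded and open and $F^{2\tau}\subset\Omega$,
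the same lemma, applied separately to $x\in F^\tau$ and $x\notin F^\tau$, gives
\begin{equation}\label{trace}
D_F(f)=\tr f(A_\Omega)-\tr f(A_{\Omega\setminus F}).
\end{equation}

We shall use two families of test functions. Fix an even Schwartz function
$\theta\ge0$ with integral one and with $\hat\theta$ supported in $[-1,1]$. Let
$$\rho(x)=\int_{x-1}^{x+1}\Big(\frac{\sin(y/10)}{y}\Big)^{10}dy .$$
Then $\hat\rho$ is supported in $[-1,1]$, the function $\rho(x)$ lies between
two positive multiples of $(1+|x|)^{-10}$, and $|\rho'|\le c\rho$. For $k\ge2$
and $1/k\le\tau\le1$, set
$$\chi_{k,\tau}(\mu)=\int_{\tau(\mu-k)}^{\tau(\mu+k)}\theta(y)\,dy,\qquad
\rho_{k,\tau}(\mu)=\rho(\tau(\mu-k))+\rho(\tau(\mu+k)).$$
Both belong to $\mathcal E_\tau$. On $[0,\infty)$ we have, for $\sigma\le\tau$,
\begin{equation}\label{major}
|\chi_{k,\tau}-1_{[0,k]}|\le c\rho_{k,\tau},\qquad
\rho_{k,\tau}\le c\rho_{k,\sigma},\qquad
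|\chi_{k,\tau}-\chi_{k,\sigma}|\le c\rho_{k,\sigma}.
\end{equation}
Since $|\hat\chi_{k,\tau}(s)|\le c|\sin(ks)/s|$, we also have
\begin{equation}\label{norms}
\int|\hat\chi_{k,\tau}|\le c\log k,\qquad
\int|\hat\rho_{k,\tau}|\le c,\qquad
\int_0^\infty\rho_{k,\tau}(\mu)\mu^2d\mu\le ck^2/\tau .
\end{equation}

The following estimate is of the type proved by Seeley \cite{Se} and Safarov
\cite{Sa}.

\begin{lemma}\label{L:point}
For $f=\chi_{k,\tau}$ or $f=\rho_{k,\tau}$, and for every compact set $F$,
$$|\delta_F(f,x)|\le\frac{c\,k^2}{\dist(x,F)\vee k^{-1}}\;1_{F^\tau}(x).$$
\end{lemma}

\pf Let $d=\dist(x,F)\le\tau$. We have $0\le f(\mu)\le c(1+\mu/k)^{-10}$, so
(\ref{heat}) gives
\begin{equation}\label{crude}
0\le[f]_U\le ck^3\qquad\text{for every open }U.
\end{equation}
This settles the case $d\le2/k$. Otherwise let $\sigma=d/2$. Then
$\delta_F(\chi_{k,\sigma},x)=\delta_F(\rho_{k,\sigma},x)=0$. By (\ref{major})
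and monotonicity, $|\delta_F(f,x)|\le c[\rho_{k,\sigma}]_{\R^3}\le
ck^2/\sigma$.\qed

\section{Wiener sausages and short times}

We begin with the mean.

\begin{proposition}\label{P:mean}
If $h$, $k$ and $\tau\le1$ vary in such a way that $hk^2\to\infty$ and
$k\tau\to\infty$, then
$$\E D_{B[0,h]}(\chi_{k,\tau})=(\kappa+o(1))\,hk^2,\qquad
\E D_{B[0,h]}(\rho_{k,\tau})=o(hk^2).$$
\end{proposition}

\pf We first construct a version of Krein's spectral shift. Let $F$ be compact,
let $U_n$ be the open ball of radius $n$ centred at $0$, and consider the
positive measures on $[0,\infty)$
$$\nu_{F,n}(dy)=\big(N_{U_n}-N_{U_n\setminus F}\big)(\sqrt{2y})\,dy .$$
The Brownian bridge representation of the heat kernel gives
\begin{align*}
s\int e^{-sy}\nu_{F,n}(dy)
&=\tr e^{s\Delta_{U_n}/2}-\tr e^{s\Delta_{U_n\setminus F}/2}\\
&=(2\pi s)^{-3/2}\int\PP\big(x+\sqrt sL\subset U_n,\
(x+\sqrt sL)\cap F\ne\emptyset\big)\,dx .
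\end{align*}
Let $n\to\infty$, and recall that $L$ and $-L$ have the same law. By the
continuity theorem for Laplace transforms, $\nu_{F,n}$ converges vaguely to the
measure $\nu_F$ determined by
\begin{equation}\label{laplace}
\int e^{-sy}\nu_F(dy)=s^{-1}(2\pi s)^{-3/2}\,\E\,m(F+\sqrt sL).
\end{equation}
Domain monotonicity of the eigenvalues shows that
\begin{equation}\label{mono}
F\subset F'\quad\Longrightarrow\quad\nu_F\le\nu_{F'} .
\end{equation}

Let $f$ be $\chi_{k,\tau}$ or $\rho_{k,\tau}$, and put
$\tilde f(y)=f(\sqrt{2y})$. By (\ref{trace}),
$D_F(f)=-\int\tilde f'\,d\nu_{F,n}$ for large $n$. The function $\tilde f'$ is
continuous on $[0,\infty)$ and is $O(y^{-11/2})$. Taking $s=1/y$ above shows
that $\nu_{F,n}[0,y]\le c_Fy^{5/2}$ for $y\ge1$, uniformly in $n$. We may thus
pass to the limit:
\begin{equation}\label{krein}
D_F(f)=-\int\tilde f'\,d\nu_F .
\end{equation}

Now let $\bar\nu_h=\E\,\nu_{B[0,h]}$ and $v(u)=\E\,m(B[0,u]+L)$. By
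(\ref{laplace}) and scaling, the Laplace transform of $\bar\nu_h$ is
$(2\pi)^{-3/2}s^{-1}v(h/s)$. Hence $\bar\nu_h$ has no atom at $0$, and
$$\bar\nu_h[0,y]=h^{-1}\Phi(hy),\qquad\text{where }\Phi(y)=\bar\nu_1[0,y].$$
By (\ref{mono}), $\bar\nu_a\ge\bar\nu_1$ for $a>1$, that is,
$$a^{-1}\big(\Phi(ay_2)-\Phi(ay_1)\big)\ge\Phi(y_2)-\Phi(y_1),
\qquad0<y_1<y_2 .$$
For a smooth function, this inequality says that the derivative is
non-decreasing. The inequality is preserved under multiplicative convolution
with a smooth non-negative kernel. Letting the kernel concentrate at $1$, we see
that $\Phi$ is convex.

By subadditivity, $u^{-1}\E\,m(S^K(0,u))\le2\,\E\,m(S^K(0,1))$ for $u\ge1$. So
(\ref{ksw}) and dominated convergence give $v(u)/u\to\E\,\Ca(L)$. The Laplace
transform of $\bar\nu_1$ is therefore asymptotic to $2\kappa s^{-2}$ as
$s\to0$. Karamata's theorem and the monotone density theorem
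(\cite{BGT}, Theorems 1.7.1 and 1.7.2) yield $\Phi'(y)\sim2\kappa y$ as
$y\to\infty$. Thus, for each $\epsilon>0$, we have
$|\Phi'(y)-2\kappa y|\le\epsilon y+c_\epsilon$ for all $y>0$.

Finally, $\int|f'|\le c$ and $\int|f'(\mu)|\mu^2d\mu\le ck^2$. Taking
expectations in (\ref{krein}), we get
$$\E D_{B[0,h]}(f)=-\int_0^\infty f'(\mu)\,\Phi'(h\mu^2/2)\,d\mu
=2\kappa h\int_0^\infty f(\mu)\mu\,d\mu+O(\epsilon hk^2+c_\epsilon).$$
The last integral is $O(k/\tau)$ for $f=\rho_{k,\tau}$. By (\ref{major}), it is
$k^2/2+O(k/\tau)$ for $f=\chi_{k,\tau}$.\qed

The pathwise estimates need three bounds on sausages. The second is a
first-moment version, with two radii, of Lemma 3.3 in \cite{CH}. The third
concerns the quantity
$$b_F(\sigma,w)=\frac1\sigma\int_{S^2}
m\big(F^w+[-\sigma,\sigma]\,\omega\big)\,d\omega ,$$
which measures the shadow that $F^w$ casts up to distance $\sigma$.

\begin{lemma}\label{L:saus}
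Let $\widetilde B$ be an independent copy of $B$. For $0<r\le\sqrt h$,
$\tau>0$ and $p\ge1$,
\begin{align}
\big\|m(B[0,h]^r)\big\|_{L^p}&\le c_p\,rh,\label{s1}\\
\E\,m\big(B[0,h]^r\cap\widetilde B[0,\infty)^\tau\big)&\le c\,r\tau\sqrt h .
\label{s2}
\end{align}
For $0<2w\le\sigma\le1$,
\begin{equation}\label{s3}
\E\,b_{B[0,t]}(\sigma,w)\le\frac{c\,(1+t)}{\log(\sigma/w)} .
\end{equation}
\end{lemma}

\pf For (\ref{s1}), cover $[0,h]$ by $\lceil h/r^2\rceil$ intervals of length
$r^2$, and use scaling and the triangle inequality.

A Brownian path comes within distance $r$ of $x$ with probability at most
$r/|x|$. So the left side of (\ref{s2}) is at most
$$\int_{|x|\le\sqrt h}\frac{r\tau}{|x|^2}\,dx
+\frac\tau{\sqrt h}\,\E\,m(B[0,h]^r)\le c\,r\tau\sqrt h .$$

For (\ref{s3}), note that $B[0,\sigma^2]^w+[-\sigma,\sigma]\omega$ lies in a
cylinder parallel to $\omega$. Its base is a planar Wiener sausage, with mean
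area at most $c\sigma^2/\log(\sigma/w)$ (see \cite{Sp}). Its height is
independent of the base and has mean at most $c\sigma$. It remains to cover
$[0,t]$ by $\lceil t/\sigma^2\rceil$ intervals of length $\sigma^2$.\qed

For the rest of this section, fix $t>0$, let $F=B[0,t]$, and allow constants to
depend on $t$. Set
\begin{equation}\label{tau}
\tau=\tau(k)=j^{-13}\qquad\text{for }2^j\le k<2^{j+1}.
\end{equation}

\begin{proposition}\label{P:short}
Almost surely, as $k\to\infty$,
$$D_F(\chi_{k,\tau})=\kappa tk^2+o(k^2),\qquad D_F(\rho_{k,\tau})=o(k^2).$$
\end{proposition}

\pf Let $j$ be large and $2^j\le k<2^{j+1}$. Let $f_k$ stand for
$\chi_{k,\tau}$ or for $\rho_{k,\tau}$. Put $n=j^6$, $h=t/n$ and
$F_i=B[(i-1)h,ih]$ for $1\le i\le n$. The variables $Y_i(k)=D_{F_i}(f_k)$ are
independent and identically distributed.

Below, $r$ runs over the numbers $\tau,\tau/2,\tau/4,\dots$ which are at least
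$2^{-j-1}$. There are at most $j+2$ of them, and they are smaller than
$\sqrt h$. By Lemma \ref{L:point}, for every compact set $G$,
\begin{equation}\label{dyadic}
|\delta_G(f_k,x)|\le ck^2\sum_r r^{-1}1_{G^r}(x).
\end{equation}

\emph{Additivity.} If $x$ belongs to at most one of the sets $F_i^\tau$, then
$\delta_F(f_k,x)=\sum_i\delta_{F_i}(f_k,x)$ by locality. At the other points we
use (\ref{dyadic}). This gives
\begin{equation}\label{add}
\Big|D_F(f_k)-\sum_{i=1}^nY_i(k)\Big|\le ck^2R_j,\qquad
R_j=\sum_{i\ne l}\sum_r r^{-1}m(F_i^r\cap F_l^\tau).
\end{equation}
Seen from the endpoint of $F_i$ which is nearer in time to $F_l$, the piece
$F_i$ is a Brownian path of duration $h$, and $F_l$ is part of an independent
Brownian path. By (\ref{s2}), $\E R_j\le cn^2j\tau\sqrt h\le cj^{-3}$. Hence
$R_j\to0$ almost surely.

\emph{Truncation.} By (\ref{dyadic}), $|Y_i(k)|\le ck^2Z_i$, where
$Z_i=\sum_rr^{-1}m(F_i^r)$. By (\ref{s1}), $\|Z_i\|_{L^p}\le c_pjh$. Put
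$Y_i'(k)=Y_i(k)1_{\{Z_i\le j^2h\}}$. Taking $p=8$, we find
$\PP(\max_iZ_i>j^2h)\le cj^{-2}$. So almost surely, for large $j$, we have
$Y_i'(k)=Y_i(k)$ for all $i$ and $k$. Taking $p=3$, we find
$$n\,\E|Y_1(k)-Y_1'(k)|\le cnk^2\,\frac{(jh)^3}{(j^2h)^2}\le\frac{ck^2}j .$$

\emph{Concentration.} For $\epsilon>0$, Hoeffding's inequality gives
$$\PP\Big(\Big|\sum_{i=1}^n\big(Y_i'(k)-\E Y_i'(k)\big)\Big|>\epsilon k^2\Big)
\le2\exp\Big(-\frac{c\epsilon^2}{nj^4h^2}\Big)\le2e^{-c\epsilon^2j^2}.$$
This remains summable in $j$ after a union bound over the $8^j$ points of
$4^{-j}\mathbb Z\cap[2^j,2^{j+1})$. Together with (\ref{add}), it shows that
almost surely $D_F(f_k)=n\,\E Y_1(k)+o(k^2)$ along these points. Proposition
\ref{P:mean} now gives the two assertions along these points.

To fill the gaps, note that $|\partial_kf_k|\le c\rho_{k,\tau}$. By
(\ref{crude}), the map $k\mapsto D_F(f_k)$ is Lipschitz on $[2^j,2^{j+1})$ with
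constant $c\,m(F^1)8^j$. Its oscillation over a gap is therefore $O(k)$.\qed

\begin{proposition}\label{P:shadow}
Almost surely, as $k\to\infty$,
\begin{equation}\label{shadow}
\sum_{p\ge0:\ 2^{-p}\ge\tau(k)}b_F\big(2^{-p},k^{-1/10}\big)\longrightarrow0 .
\end{equation}
\end{proposition}

\pf Let $j$ be as in (\ref{tau}), with $2^n\le j<2^{n+1}$. Since $b_F$
increases with its second argument, the sum is at most
$\sum_{p\le13(n+1)}b_F(2^{-p},2^{-2^n/10})$. By (\ref{s3}), the mean of this
variable is $O(n2^{-n})$, which is summable in $n$.\qed

\section{Wave packets and long times}

No randomness is involved in this section.

\begin{proposition}\label{P:long}
Let $F$ be a compact set with $m(F)=0$. Let $\tau=\tau(k)\to0$, with
$\tau\ge(\log k)^{-14}$ for large $k$. Assume that (\ref{shadow}) holds and that
\begin{equation}\label{hyp}
D_F(\chi_{k,\tau})=\alpha k^2+o(k^2),\qquad D_F(\rho_{k,\tau})=o(k^2).
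\end{equation}
Then $N_\Omega(k)-N_{\Omega\setminus F}(k)=\alpha k^2+o(k^2)$ for every
admissible $\Omega\supset F$.
\end{proposition}

Fix such an $\Omega$, and a negative integer power $T$ of $2$ with
$F^{4T}\subset\Omega$. Constants may now depend on $F$, $\Omega$ and $T$. The
operators $A_0=A_\Omega$ and $A_1=A_{\Omega\setminus F}$ act in the same space
$L^2(\Omega)$, whose norm we denote by $\|\cdot\|$. Put $w=k^{-1/10}$, and take
$k$ so large that $w<T$ and $\tau<T$.

Let $a$ be a smooth real radial function supported in the unit ball, with
$\int a^2=1$. For $x\in F^{2T}$ and $\xi\in\R^3$, consider the wave packet
$$g_{x,\xi}(y)=a_w(y-x)\,e^{i\xi\cdot y},\qquad a_w(y)=w^{-3/2}a(y/w).$$
Write $\omega=\xi/|\xi|$, and let
$\Sigma=\{\xi:\big||\xi|-k\big|\le k^{1/5}\}$. We call $(x,\xi)$
\emph{$\sigma$-free} if $\xi\in\Sigma$ and the segment
$x+[-\sigma,\sigma]\omega$ does not meet $F^w$.

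\begin{lemma}\label{L:packet}
If $\sigma\le T$, the pair $(x,\xi)$ is $\sigma$-free and
$f\in\mathcal E_\sigma$, then
$$\big\|\big(f(A_1)-f(A_0)\big)g_{x,\xi}\big\|\le c\,k^{-7/10}\int|\hat f| .$$
\end{lemma}

\pf Put $u_+(s,y)=a_w(y-x-s\omega)e^{i(\xi\cdot y-|\xi|s)}$ and
$u(s)=\frac12(u_+(s)+u_+(-s))$. Then $u(0)=g_{x,\xi}$ and $\partial_su(0)=0$.
For $|s|\le\sigma$, we have $u(s)\in C_c^\infty(\Omega\setminus F)$.

In $(\partial_s^2-\Delta)u_+$ the terms containing $|\xi|$ cancel, and the
amplitude that remains is $((\omega\cdot\nabla)^2-\Delta)a_w$. Hence
$r(s)=(\partial_s^2-\Delta)u(s)$ has the form $z\,e^{i\xi\cdot y}$, where
$z\in C_c^\infty(\Omega\setminus F)$ and $\|z\|+\|\nabla z\|\le cw^{-3}$. For
$A=A_0$ or $A_1$, Duhamel's formula reads
$$u(s)-\cos(sA)g_{x,\xi}=\int_0^sA^{-1}\sin\big((s-s')A\big)\,r(s')\,ds' .$$
Now
$$i|\xi|\,r=\omega\cdot\nabla r-e^{i\xi\cdot y}\,\omega\cdot\nabla z .$$
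Since $\|Av\|=\|\nabla v\|$ on the domain of $A$, duality gives
$\|A^{-1}\omega\cdot\nabla r\|\le\|r\|$. Also, $A^{-1}\sin(sA)$ has norm at most
$|s|$. So the integrand has norm at most $cw^{-3}/k=ck^{-7/10}$. Thus
$\cos(sA_0)g_{x,\xi}$ and $\cos(sA_1)g_{x,\xi}$ are both within $ck^{-7/10}$ of
$u(s)$, and we conclude by (\ref{cos}).\qed

For a measurable set $\Gamma\subset F^{2T}\times\R^3$, define the positive
operator
$$\Pi(\Gamma)=(2\pi)^{-3}\int_\Gamma\langle\,\cdot\,,g_{x,\xi}\rangle\,
g_{x,\xi}\,dx\,d\xi .$$
By Plancherel's theorem, $\Pi(F^{2T}\times\R^3)$ is multiplication by
$1_{F^{2T}}*a_w^2$. Write this function as $1-\eta$. Then $0\le\eta\le1$, and
$\eta$ vanishes on $F^{2T-w}$. By Lemma \ref{L:speed},
\begin{equation}\label{eta}
f(A_0)\,\eta=f(A_1)\,\eta,\qquad f\in\mathcal E_T .
\end{equation}

We sort the packets by the time for which they travel freely. Let
$\sigma_p=2^{-p}T$, and let $P$ be the largest integer with $\sigma_P\ge\tau$.
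Let $\Gamma_0$ be the set of $T$-free pairs. For $1\le p\le P$, let $\Gamma_p$
be the set of pairs which are $\sigma_p$-free but not $\sigma_{p-1}$-free. Let
$\Gamma_*$ be the rest of $F^{2T}\times\R^3$. With $\Pi_p=\Pi(\Gamma_p)$ and
$\Pi_*=\Pi(\Gamma_*)$,
\begin{equation}\label{unity}
1=\eta+\Pi_0+\Pi',\qquad\Pi'=\Pi_1+\dots+\Pi_P+\Pi_* .
\end{equation}
For a bounded positive operator $\Pi$, write
$\tr_i(\Pi,f)=\tr(\Pi f(A_i))$. This is linear and monotone in $f$.

\begin{lemma}\label{L:fixed}
As $k\to\infty$,
\begin{gather}
\tr_0(\Pi',\rho_{k,T})+\tr_1(\Pi',\rho_{k,T})=o(k^2),\label{small}\\
D_F(\chi_{k,T})=\alpha k^2+o(k^2),\qquad D_F(\rho_{k,T})=o(k^2).\label{fixed}
\end{gather}
\end{lemma}

\pf The sets $\Gamma_p$ are disjoint subsets of $F^{2T}\times\Sigma$, which has
volume $O(k^{11/5})$. Suppose that each $f_p$ is of the form $\chi_{k,\sigma}$
or $\rho_{k,\sigma}$ with $\tau\le\sigma\le\sigma_p$. Then Lemma \ref{L:packet}
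and (\ref{norms}) give
\begin{equation}\label{compare}
\sum_{p=0}^P\big|\tr_1(\Pi_p,f_p)-\tr_0(\Pi_p,f_p)\big|\le c\,k^{3/2}\log k .
\end{equation}
We claim that, for $i=0$ and $i=1$,
\begin{equation}\label{claim}
\sum_{p=1}^P\tr_i(\Pi_p,\rho_{k,\sigma_p})+\tr_i(\Pi_*,\rho_{k,\tau})=o(k^2).
\end{equation}

Take first $i=0$. Since $F^{4T}\subset\Omega$, Lemma \ref{L:speed} allows us to
compute in the whole space. For $\tau\le\sigma\le T$ we get
$$\langle\rho_{k,\sigma}(A_0)g_{x,\xi},g_{x,\xi}\rangle=q_\sigma(\xi),\qquad
q_\sigma(\xi)=\int\rho_{k,\sigma}(|\xi+\zeta/w|)\,\gamma(\zeta)\,d\zeta ,$$
where $\gamma$ is the radial Schwartz probability density proportional to
$|\hat a|^2$. The function $q_\sigma$ is radial, and $\int q_\sigma\le
ck^2/\sigma$ by (\ref{norms}). If $(x,\xi)\in\Gamma_p$ with $p\ge1$, then
$x\in F^w+[-\sigma_{p-1},\sigma_{p-1}]\omega$. Integrating in polar coordinates,
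we obtain
$$\tr_0(\Pi_p,\rho_{k,\sigma_p})\le ck^2\,b_F(\sigma_{p-1},w).$$
In the same way, since $\sigma_P<2\tau$,
$$\tr_0(\Pi_*,\rho_{k,\tau})\le ck^2\,b_F(\sigma_P,w)
+c\int_{\R^3\setminus\Sigma}q_\tau(\xi)\,d\xi .$$
In the last integral, the contribution of $|\zeta|>k^{1/10}/2$ decays faster
than any power of $k$. For the other $\zeta$, the number $|\xi+\zeta/w|$ differs
from $k$ by at least $k^{1/5}/2$, so they contribute
$O(k^2\tau^{-10}k^{-9/5})=o(k^2)$. Assumption (\ref{shadow}) now gives
(\ref{claim}) for $i=0$.

For $i=1$, the sum over $p$ is handled by (\ref{compare}). We cannot follow the
packets in $\Gamma_*$, but we can find their total contribution by subtraction.
Indeed, (\ref{trace}), (\ref{eta}), (\ref{unity}) and (\ref{compare}) give
$$\tr_0(\Pi_*,\rho_{k,\tau})-\tr_1(\Pi_*,\rho_{k,\tau})
=D_F(\rho_{k,\tau})+o(k^2),$$
which is $o(k^2)$ by (\ref{hyp}). This proves (\ref{claim}).

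By (\ref{major}), (\ref{claim}) implies (\ref{small}). The second part of
(\ref{fixed}) follows from (\ref{small}), (\ref{eta}) and (\ref{compare}). For
the first part, expand $D_F(\chi_{k,T}-\chi_{k,\tau})$ by means of (\ref{trace})
and (\ref{unity}). The term with $\eta$ vanishes. In the term with $\Pi_p$,
write
$$\chi_{k,T}-\chi_{k,\tau}=(\chi_{k,\sigma_p}-\chi_{k,\tau})
+(\chi_{k,T}-\chi_{k,\sigma_p}).$$
The first bracket is covered by (\ref{compare}). The second is zero for $p=0$,
and is bounded by $c\rho_{k,\sigma_p}$ for $p\ge1$. In the term with $\Pi_*$,
use $|\chi_{k,T}-\chi_{k,\tau}|\le c\rho_{k,\tau}$. By (\ref{claim}), the total
is $o(k^2)$, and (\ref{hyp}) finishes the proof.\qed

It remains to pass from a window of width $1/T$ to the sharp count. Instead of
following reflections at $\partial\Omega$, we couple the two spectra as in
Hoffman and Wielandt \cite{HW}. Let $(u_j)$ and $(v_l)$ be orthonormal
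eigenbases of $A_0$ and $A_1$. Let $Q_k$ be the measure on $\R^2$ which puts
mass $|\langle u_j,v_l\rangle|^2$ at the point
$(\mu_j(\Omega)-k,\ \mu_l(\Omega\setminus F)-k)$, for all $j$ and $l$. Its
marginals are the eigenvalue counting measures of $A_0-k$ and $A_1-k$.

\begin{lemma}\label{L:coupling}
For all $M,\delta>0$,
$$Q_k\big\{(x,y):\ |x|\wedge|y|\le M,\ |x-y|\ge\delta\big\}=o(k^2).$$
\end{lemma}

\pf Let $\varphi$ be one of the functions $\varphi_1(x)=\rho(Tx)$ and
$\varphi_2(x)=x\rho(Tx)$. Put $f(\mu)=\varphi(\mu-k)+\varphi(-\mu-k)$. Then
$f\in\mathcal E_T$, $\int|\hat f|\le c$ and $f^2\le c\rho_{k,T}$.

Let $X=f(A_1)-f(A_0)$, and expand $\tr X^2$ by (\ref{unity}). By (\ref{eta}),
$X\eta=0$. By Lemma \ref{L:packet},
$\tr(\Pi_0X^2)\le ck^{11/5}k^{-7/5}$. Since $X^2\le2f(A_0)^2+2f(A_1)^2$,
(\ref{small}) gives $\tr(\Pi'X^2)=o(k^2)$. Thus $\tr X^2=o(k^2)$. By
(\ref{heat}), the Hilbert--Schmidt norm of $\varphi(-A_i-k)$ tends to zero.
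Consequently
$$\int|\varphi(x)-\varphi(y)|^2dQ_k
=\tr\big(\varphi(A_1-k)-\varphi(A_0-k)\big)^2=o(k^2).$$
The map $(\varphi_1,\varphi_2):\R\to\R^2$ is continuous and injective, never
vanishes, and tends to zero at infinity. Hence
$\sum_i|\varphi_i(x)-\varphi_i(y)|^2$ is bounded away from zero on the set in
the statement.\qed

\noindent{\bf Proof of Proposition \ref{P:long}:} Let
$$\psi(x)=1_{\{x\le0\}}-\int_{Tx}^\infty\theta(y)\,dy .$$
This function is bounded, is Lipschitz on each side of $0$, and decays faster
than any power. By (\ref{heat}),
$$\tr1_{[0,k]}(A_i)=\tr\chi_{k,T}(A_i)+\tr\psi(A_i-k)+o(1).$$
In view of (\ref{trace}) and (\ref{fixed}), it suffices to prove that
\begin{equation}\label{last}
\int|\psi(x)-\psi(y)|\,dQ_k=o(k^2).
\end{equation}

Condition (\ref{adm}) implies that
$N_\Omega(\mu+1)-N_\Omega(\mu)\le c(1+\mu)^2$. Hence
$\tr\rho_{k,T}(A_0)\le ck^2$. By (\ref{fixed}), the same bound holds for $A_1$.

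Let $M>1>\delta>0$. Since $|\psi(x)|\le cM^{-1}\rho(Tx)$ for $|x|>M$, the region
$|x|\wedge|y|>M$ contributes at most $ck^2/M$ to (\ref{last}). The set in Lemma
\ref{L:coupling} contributes $o(k^2)$. On the remaining region, $|x-y|<\delta$
and $|x|\le M+1$. There we have $|\psi(x)-\psi(y)|\le c\delta$ unless
$|x|\le\delta$. So this region contributes at most
$$cM\delta k^2+c\big(N_\Omega(k+2\delta)-N_\Omega(k-2\delta)\big).$$
Divide by $k^2$, and let $k\to\infty$, then $\delta\to0$, then $M\to\infty$. By
(\ref{adm}), we obtain (\ref{last}).\qed

\section{Proof of Theorem \ref{T}}

Almost surely the Brownian path has zero volume, and the conclusions of
Propositions \ref{P:short} and \ref{P:shadow} hold for all rational $t>0$. This
event does not involve $\Omega$. On it, Proposition \ref{P:long} with
$\alpha=\kappa t$ gives the asserted asymptotics for every rational $t>0$ and
every admissible $\Omega\supset B[0,t]$.

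Let now $t\ge0$ be real, with $B[0,t]\subset\Omega$. Then
$B[0,t']\subset\Omega$ for some $t'>t$. The difference
$N_\Omega(k)-N_{\Omega\setminus B[0,t]}(k)$ is non-negative and non-decreasing
in $t$. Approximating $t$ by rationals therefore gives the result.

It remains to bound $\kappa$. The law of the first half of the bridge is
absolutely continuous with respect to that of a Brownian path, and the latter
has positive capacity in $\R^3$ \cite{DEK}. Hence $\kappa>0$.

Let $W(K)$ be the mean width of a compact set $K$, that is, the average over
$\omega\in S^2$ of $\max_{x,y\in K}\omega\cdot(x-y)$. Szeg\H o's inequality
\cite{PS}, applied to the convex hull of $K$, states in our normalization that
$\Ca(K)\le\pi W(K)$. For $K=L$ it is strict with positive probability. Indeed,
the bridge has positive probability of following a given circle through the
origin as closely as we please, and then $\Ca(L)$ is small while $W(L)$ is not.
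The mean range of a linear Brownian bridge of duration one is $\sqrt{\pi/2}$.
Therefore
$$\kappa<\frac{\pi\sqrt{\pi/2}}{2(2\pi)^{3/2}}=\frac18 .$$
\qed

\noindent{\bf Proof of Corollary \ref{C}:} The first formula follows at once
from Theorem \ref{T} and (\ref{weyl}). If $N_U(k)=c_0k^3-c_1k^2+o(k^2)$, then
$\mu_j(U)=(j/c_0)^{1/3}+c_1/(3c_0)+o(1)$. Apply this to $\Omega$ and to
$\Omega\setminus B[0,t]$, with $c_0=m(\Omega)/(6\pi^2)$, and subtract.\qed

\end{document}
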